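# Quasi-Monte Carlo at the optimal rate for parametric analytic integrands

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of many parametric PDEs and control problems satisfy $\|\partial^\nu f\|\le|\nu|!\,b^\nu$ with $b\in\ell^p$, $0<p<1$. Since 2014, the best known dimension-independent error of quasi-Monte Carlo (QMC) rules for such integrands has been $O(N^{-1/p})$. We construct digital nets with error $O(N^{-(2/p-1)+\varepsilon})$. The nets come from generalized Goppa codes, and the same points work for every $p$, every nonincreasing $b$ and every target Banach space. We prove that no deterministic algorithm has a better exponent. We also prove that the optimal exponent for randomized algorithms is $2/p-1/2$.

## 1. The problem and previous results

Let $U=[-1,1]^{\mathbb N}$ carry the uniform product measure $\mu$. Let $Z$ be a Banach space, $\sigma\ge1$, and $b_1\ge b_2\ge\dots\ge0$. Denote by $\mathcal A_\sigma(b;Z)$ the class of maps $f:U\to Z$ that are continuous in the product topology, are smooth in any finitely many variables, and satisfy

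$$\|\partial^\nu f(y)\|_Z\le(|\nu|!)^\sigma\, b^\nu \tag{1}$$

for all $y\in U$ and all finitely supported multi-indices $\nu$. We want to approximate $I(f)=\int_U f\,d\mu$ from $N$ values of $f$. Finite dimensions are included by taking $b_j=0$ for large $j$.

The main case is the analytic one, $\sigma=1$. Larger $\sigma$ describes Gevrey regularity. After rescaling $f$ and $b$, the class $\mathcal A_1$ contains the following.

* Solutions of affine-parametric operator equations (Section 7).
* Maps satisfying (1) with $(|\nu|+a)!$ in place of $|\nu|!$, as in [GKK], because $(n+a)!\le2^{n+a}a!\,n!$.
* $(b,\delta)$-holomorphic maps. These are holomorphic and bounded by $1$ on all polydiscs $\{|z_j-y_j|\le R_j\}$ with $y\in U$ and $\sum R_jb_j\le\delta$. Cauchy's estimate with $R_j=\delta\nu_j/(|\nu|b_j)$ gives (1) with $eb/\delta$ in place of $b$.

The following is known for $b\in\ell^p$, $0<p<1$.

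**Equal-weight rules.** Kuo, Schwab and Sloan [KSS] obtained the exponent $\min(1/p-1/2,\,1-\varepsilon)$ with randomly shifted lattice rules. Dick, Kuo, Le Gia, Nuyens and Schwab [DKLNS] obtained $1/p$ with interlaced polynomial lattice rules built for the given $b$ and $p$. This was extended to holomorphic integrands in [DLS] and to Banach-valued integrands in [GKK]. (Section 5.4 of [GKK] prints the order as $\lfloor1/p\rfloor+1$, but the estimate proved there has order $1/p$.) The exponent is still $1/p$ in the recent work of Rohner and Schwab [RS], which covers Gevrey integrands. Medians of randomized nets can adapt to unknown weights and smoothness; see Pan [P].

**General rules.** Zech and Schwab [ZS] proved that Smolyak quadrature, with signed weights and nodes adapted to $b$, achieves the exponent $2/p-1$ for holomorphic integrands. See [DNPS] for recent extensions.

**Lower bounds.** Adcock, Dexter and Moraga [ADM] determined the optimal exponent for $L^2$ approximation of holomorphic functions. Their lower bounds do not apply to integration.

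To my knowledge, three questions have remained open. Can equal-weight rules beat $1/p$ and match Smolyak quadrature? Can any deterministic method beat $2/p-1$? What is the optimal exponent with randomization? We answer all three.

## 2. Results

Let $N=2^m$ with $m\ge1$. In Section 4 we attach to each irreducible $g\in\mathbb F_2[X]$ of degree $m$ an equal-weight rule $Q_g$ with $N$ nodes and a number $\Lambda(g)\ge0$. Both depend on $g$ alone.

**Theorem 1 (universal QMC rules).** *The average of $\Lambda(g)$ over the irreducible polynomials of degree $m$ is at most $2$. Suppose that $r>\sigma\ge1$, $\gamma>r+2\sigma$, and $b_j\le Kj^{-r}(\log 2j)^{-\gamma}$ for all $j$. Then for every $g$ and every Banach space $Z$,*

$$\sup_{f\in\mathcal A_\sigma(b;Z)}\|I(f)-Q_gf\|\le C\,(1+\Lambda(g)^\sigma)\,N^{-(2r-\sigma)},$$

*where $C$ depends only on $K,r,\gamma,\sigma$.*

Fix, once and for all, one $g$ of each degree with $\Lambda(g)\le4$. At least half of the irreducible polynomials qualify, and one can be found deterministically in time polynomial in $N$.

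A nonincreasing $b\in\ell^p$ satisfies $b_j\le\|b\|_pj^{-1/p}$. If $\sigma p<1$, Theorem 1 therefore applies with every $r\in(\sigma,1/p)$ and gives

$$\sup_{f\in\mathcal A_\sigma(b;Z)}\|I(f)-Q_gf\|=O\big(N^{-(2/p-\sigma)+\varepsilon}\big)\qquad\text{for every }\varepsilon>0. \tag{2}$$

The exponent $2/p-\sigma$ exceeds $1/p$ throughout this range.

For the lower bounds, an algorithm may choose its nodes adaptively and process the values nonlinearly. Let $e_N^{\rm det}(b)$ be the least worst-case error on $\mathcal A_1(b;\mathbb R)$ of deterministic algorithms using at most $N$ values. Let $e^{\rm ran}_N(b)$ be the least worst-case root-mean-square error of randomized algorithms using at most $N$ values in expectation on each input. The nodes, stopping rule and output of a randomized algorithm are measurable functions of its random seed and the previous values.

**Theorem 2 (lower bounds).** *Let $b\in\ell^1$ and $B=(1+\|b\|_1)^2$. For every integer $N\ge1$,*

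$$e_N^{\rm det}(b)\ge\frac{N\,b_{2N}^2}{3B},\qquad e_N^{\rm ran}(b)\ge\frac{\sqrt N\;b_{20N}^2}{6B\sqrt{2\log(8000N^2)}}.$$

**Theorem 3 (randomized upper bound).** *Let $b\in\ell^p$ with $\sigma p<1$, and let $Z$ be a Hilbert space. For every integer $N\ge1$ there is a randomized linear rule $R_N$, using at most $N$ values in expectation, such that*

$$\sup_{f\in\mathcal A_\sigma(b;Z)}\big(\mathbb E\|I(f)-R_Nf\|^2\big)^{1/2}\le C\,N^{-(2/p-1/2)},$$

*where $C$ depends only on $\|b\|_p,p,\sigma$.*

Combine (2) and Theorem 3 with Theorem 2 for the sequence $b_j=(j\log^2(j+1))^{-1/p}$, which lies in $\ell^p$. This gives the answer to the three questions.

**Corollary.** *Let $0<p<1$. The supremum of the exponents $a$ for which error $O(N^{-a})$ is achievable on $\mathcal A_1(b;\mathbb R)$, for every nonincreasing $b\in\ell^p$, is as follows.*

| Algorithms | Optimal exponent |
|---|---|
| deterministic equal-weight rules | $2/p-1$ |
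| all deterministic algorithms | $2/p-1$ |
| all randomized algorithms | $2/p-1/2$ |

For example, when $b_j\asymp j^{-3}$, the QMC order rises from $3-\varepsilon$ to $5-\varepsilon$. For $\sigma=1$ and $b_j=j^{-r}(\log2j)^{-\gamma}$ as in Theorem 1, the nets are optimal among deterministic algorithms up to a power of $\log N$.

**Method and credit.** We show that a derived map inherits the factorial bounds (1), and pass from scalar to Banach-valued error bounds by duality. Similar steps appear in Guth, Kritzer and Kunisch [GKK]. Their derived map is the Riccati feedback operator. Ours is the integrand viewed as a function of the *binary digits* of its parameters. This turns quadrature into a weighted coding problem.

Victoir [V] and Kuperberg [K] used codes to build cubature formulas of fixed polynomial degree. Here all degrees must be handled at once, with unequal variables and with the factor $|\nu|!$. We use Goppa codes [G] whose locators are irreducible polynomials of different degrees, a generalization due to Bezzateev and Shekhunova [BS]; see also [LPZW]. Averaging over the Goppa polynomial controls the factorials, and the distance of the code doubles the gain from the decay of $b$.

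## 3. Regularity in the binary digits

Index the digits by $i=(j,k)\in\mathbb N^2$ and put $c_i=b_j2^{-k}$. For a finite set $u$ write $c^u=\prod_{i\in u}c_i$, and likewise for other sequences. Given a finite $J\subset\mathbb N^2$ and $f\in\mathcal A_\sigma(b;Z)$, define

$$F(z)=f(y(z)),\qquad y_j(z)=\sum_{k:(j,k)\in J}2^{-k}z_{jk},\qquad z\in[-1,1]^J .$$

Let $\xi_i$ be independent uniform signs, and put $\hat F(u)=\mathbb E[F(\xi)\xi^u]$ for $u\subset J$.

For a function $\varphi$ of one variable let $\Delta\varphi=\frac12\varphi(1)+\frac12\varphi(-1)-\varphi(0)$. Let $T_uF\in Z$ be obtained by applying $\Delta$ in each variable $z_i$ with $i\in u$ and setting the other variables to $0$.

**Lemma 4.** *For every $u\subset J$:*

(a) $\|\hat F(u)\|\le(|u|!)^\sigma c^u$;

(b) $\|T_uF\|\le((2|u|)!)^\sigma(c^u)^2$;

(c) $\|I(f)-\mathbb EF(\xi)\|\le2^\sigma\sum_{i\notin J}c_i^2$.

Part (a) is a version of Yoshiki's bound on Walsh coefficients [Y].

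*Proof.* Each left-hand side is the norm of an integral of $f$ against a finite signed measure. If $G$ is a real-linear functional on $Z$ of norm at most $1$, then $G\circ f\in\mathcal A_\sigma(b;\mathbb R)$. By Hahn–Banach we may therefore assume $Z=\mathbb R$. This is the duality argument of [GKKSS] and [GKK, Theorem 5.1].

For a multi-index $\alpha$ on $J$, put $\nu_j=\sum_k\alpha_{jk}$. The chain rule gives $\partial^\alpha F(z)=\big(\prod 2^{-k\alpha_{jk}}\big)(\partial^\nu f)(y(z))$. Hence $F$ inherits (1):

$$|\partial^\alpha F|\le(|\alpha|!)^\sigma c^\alpha. \tag{3}$$

In one variable,

$$\frac{\varphi(1)-\varphi(-1)}2=\frac12\int_{-1}^1\varphi'(t)\,dt,\qquad \Delta\varphi=\frac12\int_{-1}^1(1-|t|)\varphi''(t)\,dt .$$

Applying the first identity in each variable of $u$ and using (3) gives (a). The second identity gives (b) in the same way.

For (c), enlarge $J$ by one index $i$. Then $\mathbb EF(\xi)$ changes by an average of second differences $\Delta$ in the variable $z_i$. By (3) this change is at most $2^\sigma c_i^2$. Exhaust $\mathbb N^2$ one index at a time. The sums $\sum_{k\ge1}2^{-k}\xi_{jk}$ are independent and uniform on $[-1,1]$. By continuity of $f$ and dominated convergence, the expectations tend to $I(f)$. ∎

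## 4. The nets and the proof of Theorem 1

### 4.1 Construction

Let $N=2^m$. For $i=(j,k)$ put $n_i=jk^2$, and take $J=\{i:n_i\le N\}$. Make two lists, breaking ties lexicographically:

* the elements of $J$, in order of nondecreasing $n_i$;
* the irreducible polynomials in $\mathbb F_2[X]$ **of degree different from $m$**, in order of nondecreasing degree.

Let $\pi_i$ be the polynomial whose position in the second list equals the position of $i$ in the first. Put $d_i=\deg\pi_i$.

Now let $g$ be irreducible of degree $m$. Identify the field $\mathbb F_2[X]/(g)$ with $\mathbb F_2^m$ through coefficient vectors. Each $\pi_i$ is invertible in this field, so we may define

$$h_i=\pi_i'/\pi_i \bmod g\ \in\mathbb F_2^m .$$

The nodes, indexed by $x\in\mathbb F_2^m$, and the rule are

$$y^{(x)}_j=\sum_{k:\,jk^2\le N}2^{-k}(-1)^{x\cdot h_{jk}},\qquad Q_gf=\frac1N\sum_{x\in\mathbb F_2^m}f(y^{(x)}).$$

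In particular, $y_j^{(x)}=0$ for $j>N$. In the coordinates $(1-y_j)/2$, the nodes form a base-2 digital net shifted to the centres of its dyadic cells. Its $j$-th generating matrix has rows $h_{j1},h_{j2},\dots$.

Define

$$D_g=\Big\{\emptyset\ne u\subset J:\sum_{i\in u}h_i=0\Big\},\qquad w_i=\frac1{4d_i^2\,2^{d_i}},\qquad \Lambda(g)=N\sum_{u\in D_g}|u|!\,w^u,$$

and write $d(u)=\sum_{i\in u}d_i$. For fixed $m$, the objects $J,\pi_i,d_i,w_i$ do not depend on $g$.

### 4.2 Counting

Let $L_d$ be the number of irreducible polynomials of degree $d$ over $\mathbb F_2$. Gauss's identity $\sum_{e\mid d}eL_e=2^d$ gives $dL_d\le2^d$. It then gives $dL_d\ge2^d-(2^{\lfloor d/2\rfloor+1}-2)\ge2^{d-1}$. Thus

$$\frac{2^d}{2d}\le L_d\le\frac{2^d}d. \tag{4}$$

Also, for every $t>0$,

$$\#\{i\in\mathbb N^2:n_i\le t\}\le\sum_{k\ge1}t/k^2\le2t. \tag{5}$$

**Lemma 5.** *For $i\in J$ we have $2^{d_i}/d_i\le16n_i$ and $d_i\le10\log_2(2n_i)$.*

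*Proof.* Put $d=d_i$. The first inequality is trivial for $d\le2$. If $d\ge3$, choose $e\in\{d-1,d-2\}$ with $e\neq m$. All irreducible polynomials of degree $e$ precede $\pi_i$ in the second list. By (5), the position of $\pi_i$ is at most $2n_i$. So (4) gives $2n_i\ge L_e\ge2^d/(8d)$.

Since $d\le2\cdot2^{d/2}$, the first inequality implies $2^{d/2}\le32n_i$. This gives the second. ∎

### 4.3 The code

The next lemma adapts the two classical arguments for binary Goppa codes [G; MS, Chapter 12].

**Lemma 6.** *Let $\emptyset\ne u\subset J$.*

(a) *If $u\in D_g$, then $d(u)>2m$.*

(b) *If $g$ is uniformly distributed on the irreducible polynomials of degree $m$, then $\Pr(u\in D_g)\le d(u)/N$.*

*Proof.* The polynomial $\Phi=\prod_{i\in u}\pi_i$ is squarefree, is coprime to $g$, and has degree $d(u)\ge1$. We have $\sum_{i\in u}h_i=\Phi'/\Phi \bmod g$. Hence $u\in D_g$ if and only if $g\mid\Phi'$.

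Over $\mathbb F_2$, a derivative contains only even powers of $X$, and every such polynomial is a square. So $\Phi'=\Psi^2$, where $\Psi$ does not depend on $g$. Moreover $\Psi\ne0$. Otherwise $\Phi$ itself would contain only even powers and would be a square.

Since $g$ is irreducible, $u\in D_g$ if and only if $g\mid\Psi$. As $\deg\Psi<d(u)/2$, this proves (a).

The polynomial $\Psi$ has at most $d(u)/(2m)$ irreducible factors of degree $m$. By (4) there are at least $N/(2m)$ choices for $g$. This proves (b). ∎

**Lemma 7.** *The average of $\Lambda(g)$ is at most $2$.*

*Proof.* By (4), at most $2^d/d$ indices have $d_i=d$. Therefore

$$\sum_{i\in J}w_i\le\sum_{i\in J}d_iw_i\le\sum_{d\ge1}\frac1{4d^2}<\frac12 .$$

A set of size $n$ has $n!$ orderings. Lemma 6(b) thus gives

$$\mathbb E\Lambda(g)\le\sum_{\emptyset\ne u\subset J}d(u)\,|u|!\,w^u\le\sum_{n\ge1}\ \sum_{i_1,\dots,i_n\in J}(d_{i_1}+\dots+d_{i_n})\,w_{i_1}\cdots w_{i_n}\le\sum_{n\ge1}n2^{-n}=2.\qquad∎$$

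### 4.4 The error bound

On $\{\pm1\}^J$ we have the finite expansion $F(z)=\sum_{u\subset J}\hat F(u)z^u$. Orthogonality of characters gives

$$\frac1N\sum_x\prod_{i\in u}(-1)^{x\cdot h_i}=\begin{cases}1,&u\in D_g\cup\{\emptyset\},\\0,&\text{otherwise.}\end{cases} \tag{6}$$

Hence $Q_gf=\mathbb EF(\xi)+\sum_{u\in D_g}\hat F(u)$. By Lemma 4,

$$\|I(f)-Q_gf\|\le2^\sigma\sum_{n_i>N}c_i^2+\sum_{u\in D_g}(|u|!)^\sigma c^u. \tag{7}$$

All constants below depend only on $K,r,\gamma,\sigma$. We have $\log(2jk^2)\le2k\log(2j)$, and $2^{-k}$ decays faster than every power of $k$. The hypothesis on $b$ therefore gives

$$c_i\le K_0\,n_i^{-r}(\log2n_i)^{-\gamma}\qquad(i\in\mathbb N^2). \tag{8}$$

*The first sum in (7).* Split it into the ranges $2^lN<n_i\le2^{l+1}N$ for $l\ge0$. By (5) and (8), it is at most

$$C\sum_{l\ge0}(2^lN)^{1-2r}\le C'N^{1-2r}\le C'N^{\sigma-2r}.$$

*The second sum in (7).* Lemma 5 and (8) give $c_i\le K_1d_i^{\,r-\gamma}2^{-rd_i}$ for $i\in J$. Define

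$$v_i=c_i\,w_i^{-\sigma}\,2^{(r-\sigma)d_i}.$$

Then $v_i\le V(d_i)$, where $V(d)=4^\sigma K_1d^{\,r+2\sigma-\gamma}$. Since $\gamma>r+2\sigma$, we have $V(d)\le1$ for all but finitely many $d$. At most $2^d$ indices have $d_i=d$. Hence, for all $m$ and all $u\subset J$,

$$v^u\le C_0:=\prod_{d\ge1}\max(1,V(d))^{2^d}<\infty.$$

For $u\in D_g$, Lemma 6(a) gives $2^{d(u)}>N^2$. Thus

$$(|u|!)^\sigma c^u=(|u|!\,w^u)^\sigma\;v^u\;2^{-(r-\sigma)d(u)}\le C_0\,N^{-2(r-\sigma)}\,(|u|!\,w^u)^\sigma .$$

Sum over $D_g$, using $\sum t_u^\sigma\le(\sum t_u)^\sigma$ for $t_u\ge0$. The second sum in (7) is then at most

$$C_0N^{-2(r-\sigma)}\big(\Lambda(g)/N\big)^\sigma=C_0\,\Lambda(g)^\sigma N^{-(2r-\sigma)}.$$

Together with Lemma 7, this proves Theorem 1. ∎

**Finding $g$.** By Markov's inequality, a random irreducible $g$ satisfies $\Lambda(g)\le2/\eta$ with probability at least $1-\eta$. The choice can also be certified. By (6),

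$$\Lambda(g)=\sum_{x\in\mathbb F_2^m}\ \sum_{n=1}^{|J|}n!\;e_n\Big(\big((-1)^{x\cdot h_i}w_i\big)_{i\in J}\Big),$$

where $e_n$ is the $n$-th elementary symmetric polynomial. Since $|J|\le2N$, this takes $O(N^3)$ operations on rationals of polynomial length. There are at most $N$ candidates for $g$.

## 5. Proof of Theorem 2

Let $A$ be a real symmetric $s\times s$ matrix. Write $\bar y=(y_1,\dots,y_s)^{\mathsf T}$ and put

$$f_A(y)=B^{-1}b_s^2\;\bar y^{\mathsf T}A\bar y,\qquad\text{so that}\qquad I(f_A)=\frac{b_s^2\operatorname{tr}A}{3B}. \tag{9}$$

We may assume $b_s>0$, since otherwise the bounds are trivial. Suppose that all $|A_{jl}|\le1$. Since $sb_s\le\|b\|_1$, we have for $j,l\le s$

$$|f_A|\le\frac{\|b\|_1^2}B\le1,\qquad|\partial_jf_A|\le\frac{2\|b\|_1b_s}B\le b_j,\qquad|\partial_j\partial_lf_A|\le2b_jb_l .$$

All other derivatives vanish, so $f_A\in\mathcal A_1(b;\mathbb R)$.

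**Deterministic algorithms.** We use the dimension count behind Stroud's lower bound for cubature [S]. Take $s=2N$ and run the algorithm on the zero function. Let $P$ be the orthogonal projector in $\mathbb R^s$ onto the orthogonal complement of the vectors $\bar y$ of the nodes it uses. Then $|P_{jl}|\le1$ and $\operatorname{tr}P\ge N$.

Both $f_P$ and $-f_P$ vanish at all these nodes, so the algorithm returns the same output for both. For one of them, the error is at least $I(f_P)\ge Nb_{2N}^2/(3B)$.

**Randomized algorithms.** We use Bakhvalov's method of averaging over random inputs. Take $s=20N$. Let $A$ be a standard Gaussian vector in the space of symmetric matrices with inner product $\langle A,A'\rangle=\operatorname{tr}(AA')$, independent of the seed. Its entries have variance at most $1$.

Put $\rho=\sqrt{2\log(20s^2)}$ and let $E$ be the event $\max|A_{jl}|\le\rho$. Then

$$\Pr(E^c)\le2s^2e^{-\rho^2/2}=1/10 .$$

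Give the algorithm the input $f_{A/\rho}$, which belongs to the class on $E$. If it asks for more than $10N$ values, abort it and output $0$. By Markov's inequality, the probability that $E$ holds and the algorithm is aborted is at most $1/10$. By adding evaluations at $y=0$, we may assume that it takes exactly $10N$ values.

Fix the seed. Each function value is a known multiple of a linear measurement $\langle A,\bar y\bar y^{\mathsf T}\rangle$. Let $W$ be the span of the measured matrices $\bar y\bar y^{\mathsf T}$. Given the observed values, $A$ is Gaussian with covariance equal to the orthogonal projector onto $W^\perp$. This follows by induction on the number of measurements, since each new measurement is a fixed linear functional once the previous values are given.

Define $P$ from the nodes as before. Then $P\in W^\perp$ and $\operatorname{tr}P\ge10N$. The conditional variance of $\operatorname{tr}A=\langle A,\mathrm{Id}\rangle$ is therefore at least

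$$\langle P,\mathrm{Id}\rangle^2/\langle P,P\rangle=\operatorname{tr}P\ge10N .$$

Consequently, any estimate computed from the observations lies within $\sqrt N$ of $\operatorname{tr}A$ with probability at most $2\sqrt N/\sqrt{20\pi N}<3/10$.

By (9), the following three events thus hold together with probability at least $1/2$:

* $E$ occurs;
* the algorithm is not aborted;
* its error is at least $b_s^2\sqrt N/(3B\rho)$.

By Fubini's theorem, the worst-case mean absolute error of the original algorithm is at least $b_s^2\sqrt N/(6B\rho)$. The root-mean-square error is no smaller. ∎

**Remark.** The polynomials $f_A$ with $|A_{jl}|\le1$ are bounded by $(\|b\|_1+\delta)^2/B$ on every complex polydisc $\{|z_j|\le1+R_j\}$ with $R_j\ge0$ and $\sum R_jb_j\le\delta$. So Theorem 2 also holds, up to a constant, for $(b,\delta)$-holomorphic integrands. In particular, the exponent $2/p-1$ of [ZS] is optimal among deterministic methods.

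## 6. Proof of Theorem 3

We sample the terms of a sparse-grid expansion at random and reweight them, in the spirit of the unbiased estimators of Rhee and Glynn [RG]. The gain from second differences is the cancellation exploited in [ZS].

By Lemma 4(c), we can choose a finite $J$ such that $\|I(f)-\mathbb EF(\xi)\|\le N^{-2/p}$ for all $f$ in the class. In each variable, averaging over $\pm1$ equals evaluation at $0$ plus $\Delta$. Expanding the product over $J$ gives

$$\mathbb EF(\xi)=\sum_{u\subset J}T_uF .$$

Computing $T_uF$ takes at most $3^{|u|}$ values of $f$. Put $a_u=2^{\sigma|u|}(|u|!)^\sigma c^u$. Since $(2n)!\le4^n(n!)^2$, Lemma 4(b) gives $\|T_uF\|\le a_u^2$. We discard the sets with $a_u=0$.

Let $\kappa=\sum_{i\in\mathbb N^2}c_i^p=\|b\|_p^p/(2^p-1)$. Then $\sum_{|u|=n}(c^u)^p\le\kappa^n/n!$. Since $\sigma p<1$,

$$\sum_{u\subset J}3^{|u|}a_u^p\le S:=\sum_{n\ge0}(3\cdot2^{\sigma p}\kappa)^n(n!)^{\sigma p-1}<\infty .$$

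Let $\beta_u$ be independent Bernoulli variables with means $q_u=\min(1,Na_u^p/S)$, and define

$$R_Nf=\sum_{u\subset J}\frac{\beta_u}{q_u}\,T_uF .$$

The expected number of function values is at most $\sum3^{|u|}q_u\le N$, and $\mathbb ER_Nf=\mathbb EF(\xi)$.

Only terms with $q_u<1$, that is $a_u^p<S/N$, contribute to the variance. Variances of independent terms add in a Hilbert space, so

$$\mathbb E\|R_Nf-\mathbb ER_Nf\|^2\le\sum_{q_u<1}\frac{a_u^4}{q_u}=\frac SN\sum_{q_u<1}a_u^{4-2p}\,a_u^p\le\frac SN\Big(\frac SN\Big)^{4/p-2}S=S^{4/p}N^{1-4/p}.$$

Taking square roots and adding the bias $N^{-2/p}$ proves the theorem. ∎

## 7. Operator equations and feedback control

Let $G(y)=G_0+\sum_jy_jG_j$ be bounded operators between two Banach spaces. Suppose that $\|G_j\|\le Kj^{-1/p}$ with $0<p<1$, and that $\|G(y)^{-1}\|\le M$ on $U$.

Then $y\mapsto G(y)^{-1}$ is continuous. A derivative of order $n$ is a signed sum of $n!$ products $G^{-1}G_{j_1}G^{-1}\cdots G_{j_n}G^{-1}$. Hence $M^{-1}G^{-1}$ satisfies (1) with $\sigma=1$ and $b_j=MKj^{-1/p}$. By (2),

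$$\Big\|\int_UG(y)^{-1}d\mu(y)-\frac1N\sum_xG(y^{(x)})^{-1}\Big\|=O\big(N^{-(2/p-1)+\varepsilon}\big)$$

in operator norm. This improves the QMC rates for the elliptic problems of [KSS] and the operator equations of [DKLNS].

It also covers the mean Riccati feedback of [GKK] for affine dynamics. There the optimality system is an affine family $G(y)$ with uniformly bounded inverse [GKK, Theorem 3.2]. For a fixed horizon, the Riccati operator is, up to sign, the map from the initial state to the initial adjoint state. It is therefore $G(y)^{-1}$ composed with two fixed bounded maps.

## 8. What is not claimed

The results concern rates. The constant in Theorem 1 is independent of the dimension, but the bound we obtain for it is large, and we make no claim about performance at small $N$. The proofs use the uniform measure and do not cover Gaussian parameters.

Two questions remain open. For $\sigma>1$, we only locate the optimal deterministic equal-weight exponent in $[2/p-\sigma,\,2/p-1]$. Also, the rule in Theorem 3 has signed weights, and we do not know whether randomized equal-weight rules can reach $2/p-1/2$.
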